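\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wit}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title[A scalar equation with no inertial manifold]
{Global attractors for scalar reaction-diffusion equations in three dimensions. An equation with no inertial manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a bounded domain $U\subset\R^3$ and a smooth dissipative nonlinearity $f$ such that the scalar equation $u_t=\Delta u+f(x,u)$, with Neumann boundary conditions, has no inertial manifold. Its global attractor has a tangent vector which decays faster than any exponential under the linearized flow. Hence the attractor lies in no finite-dimensional Lipschitz graph, and its dynamics is not bi-Lipschitz conjugate to that of a Lipschitz ordinary differential equation. Thus the theorem of Mallet-Paret and Sell for the cube does not extend to general three-dimensional domains. The domain is a sector of a solid of revolution whose opening is an irrational multiple of $\pi$. We also obtain a non-autonomous linear-dissipative family for which the Sacker-Sell spectrum contains a half-line and the cocycle attractor contains a superexponentially decaying solution.
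\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}\noindent
This paper is concerned with the reduction to finitely many variables of the dynamics on the attractor of a scalar reaction-diffusion equation. We show that a Lipschitz reduction can be impossible in three space dimensions, even for an autonomous equation with constant diffusion and a $C^\infty$ nonlinearity.
\par
Caraballo, Langa, Obaya and Sanz~\cite{clos} studied the attractors of scalar linear-dissipative equations over a minimal and uniquely ergodic flow, when the upper Lyapunov exponent of the linear part vanishes. In both the regular and the chaotic situations that they describe, all or almost all the sections of the attractor are segments, so that the dynamics is one-dimensional. The reason is the continuous separation of Pol\'a\v{c}ik and Tere\v{s}\v{c}\'ak~\cite{pote} and Shen and Yi~\cite{shyi}, which isolates the principal bundle from all the other modes. Once the exponent is positive, one direction is in general not enough, and the basic question is whether finitely many are. This is the inertial manifold problem of Foias, Sell and Temam~\cite{fst}; see Zelik~\cite{zeli} for a survey.
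\par
For scalar equations on an interval the answer is affirmative, also with advection terms (Kostianko and Zelik~\cite{koze}; see Kukavica~\cite{kuka} for recent work). Mallet-Paret and Sell~\cite{mase} proved that every dissipative equation $u_t=\Delta u+f(x,u)$ with $f\in C^3$ has an inertial manifold on a rectangle and on the three-dimensional cube. Their method of spatial averaging, revisited by Kostianko et al.~\cite{klsz}, uses the arithmetic of these domains, and leaves open whether the result depends on the shape of the domain or only on its dimension. In the negative direction, Mallet-Paret, Sell and Shao~\cite{mss} excluded {\em normally hyperbolic\/} inertial manifolds for a scalar equation in dimension four, and Romanov~\cite{roma} did so for systems in dimension three. Attractors with no Lipschitz reduction at all were found by Eden, Kalantarov and Zelik~\cite{ekz} for abstract parabolic equations, and in~\cite{koze} for reaction-diffusion-advection systems. We know of no published example of this kind for a scalar reaction-diffusion equation.
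\par
Our main result, Theorem~\ref{teor-main}, gives one in dimension three. We exhibit a bounded domain $U\subset\R^3$ and a function $f\in C^\infty(\bar U\times\R)$, equal to $-u$ for large $|u|$, such that the attractor of the Neumann problem has a tangent vector with Lyapunov exponent $-\infty$, whose direction tends weakly to zero. This excludes every inertial manifold, normally hyperbolic or not. Since the obstruction lies in the attractor, it cannot be removed by modifying the equation away from it. The boundary of $U$ consists of smooth faces meeting at right angles, as for the cube. We do not treat domains with smooth boundary or planar domains.
\par
The paper is organized as follows. Section~\ref{sec-preli} contains the notions of finite-dimensional reduction that we use. In Section~\ref{sec-domain} we introduce the domain and an auxiliary equation with a two-parameter family of equilibria. It is obtained by composing the solutions of Pinney's isochronous equation~\cite{pinn} with a harmonic angle.
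\par
Section~\ref{sec-linear} studies the linearizations at these equilibria. The irrational opening of $U$ makes the gaps between high eigenvalues small, and modes with different angular momenta move at different speeds along the family. It follows that every sufficiently high spectral gap closes at some equilibrium. We obtain a bounded curve of equilibria carrying a smooth eigenfunction whose eigenvalue goes from a negative value to $+\infty$.
\par
Section~\ref{sec-slow} shows that such curves can be followed exactly, at a very low speed, by means of small controls with shrinking supports. In Section~\ref{sec-main} both controls, one for the orbit and one for its tangent vector, are absorbed into a single autonomous nonlinearity. We finish with a consequence for the non-autonomous linear-dissipative equations.
\par
Several ideas are borrowed. Superexponential decay through successive transfers between modes appears in Meshkov~\cite{mesh} and in~\cite{ekz,koze}. Orbits of scalar equations accumulating on a continuum of equilibria were constructed by Pol\'a\v{c}ik and Rybakowski~\cite{pory} and Pol\'a\v{c}ik and Simondon~\cite{posi}. Following a curve of steady states by finite-dimensional feedback is the quasi-static method of Coron and Tr\'elat~\cite{cotr}, and our feedback is built from the classical Hautus test and controllability Gramian.

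\section{Basic notions}\label{sec-preli}\noindent
We consider the problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll} u_t=\Delta u+f(x,u)\,, & x\in U,\\[.1cm]
\partial u/\partial n=0\,, & x\in\partial U,\end{array}\right.
\end{equation}
and we call $f$ {\em dissipative\/} if $f\in C^\infty(\bar U\times\R)$ and $f(x,u)=-u$ for large $|u|$. Then~\eqref{eq} generates a semiflow on each of the spaces $X=L^2(U)$, $H^1(U)$, $C(\bar U)$. The three semiflows have the same global attractor $\A$, which is the union of the bounded entire orbits and has finite fractal dimension (see Carvalho et al.~\cite{calaro}).
\begin{defi}\label{defi-red}
(i) A set $\mathcal M\subset X$ is {\em locally a finite-dimensional Lipschitz graph\/} if each of its points has a neighbourhood $\mathcal O$ for which there is a bounded linear map $\Pi:X\to\R^n$ with $\|u_1-u_2\|\le|\Pi(u_1-u_2)|$ for all $u_1,u_2\in\mathcal M\cap\mathcal O$.
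\par
(ii) An {\em inertial manifold\/} is a closed, positively invariant and exponentially attracting manifold with property (i). In particular, it contains $\A$.
\par
(iii) A {\em Lipschitz inertial form\/} is a bi-Lipschitz embedding of $\A$ in some $\R^n$ which carries solutions of~\eqref{eq} to solutions of an ordinary differential equation with Lipschitz right-hand side.
\end{defi}
Property (i) holds for the graphs over spectral subspaces constructed in~\cite{fst,mase}, and for every finite-dimensional $C^1$ submanifold.
\begin{nota}
The following observation explains the shape of the construction. If $w$ solves $w_t=\Delta w+h(t,x)\,w$, then the quotient $\langle(-\Delta-h)w,w\rangle/\|w\|_{L^2}^2$ has time derivative at most $\|h_t\|_\infty$. Therefore a tangent vector can decay superexponentially only along an orbit of infinite length. Our orbit will oscillate for ever near an arc of equilibria.
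\end{nota}

\section{The domain and a family of equilibria}\label{sec-domain}\noindent
We use cylindrical coordinates $(\rho,x_3,\varphi)$ in $\R^3$, and write $x'=(\rho,x_3)=(r\cos\vartheta,r\sin\vartheta)$. Fix a smooth bounded planar domain $M$ with $\bar M\subset\{\rho>0\}$, diffeomorphic to an annulus, symmetric under $x_3\mapsto-x_3$, and such that
\[
M\cap\{\rho>3/4\}=\{r<1,\ \rho>3/4\}\,.
\]
Thus $\rho\le1$ on $\bar M$, with equality only at $x_*=(1,0)$. Our domain is
\begin{equation}\label{U}
U=\{x'\in M,\ 0<\varphi<\beta\}\,,\qquad \beta=\pi/\alpha\,,\quad\alpha=\sqrt2\,.
\end{equation}
Even reflection in $\varphi$ turns the Neumann problem on $U$ into one on the smooth manifold with boundary $\bar M\times\R/2\beta\Z$, so the usual regularity theory applies. Functions on $M$ are regarded as functions on $U$ independent of $\varphi$. On them the Laplacian is $\Delta_M=\partial_\rho^2+\rho^{-1}\partial_\rho+\partial_{x_3}^2$, and integrals over $M$ are taken with respect to $\rho\,d\rho\,dx_3$.
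\begin{prop}\label{prop-angle}
There is a smooth map $Y:\bar M\to\R/2\pi\Z$, analytic and surjective on $M$, with $\Delta_MY=0$, $\partial Y/\partial n=0$ and $\nabla Y\neq0$ on $\bar M$. Besides, $Y(x_*)=0$ and $Y$ is odd in $\vartheta$ near $x_*$.
\end{prop}
\begin{proof}
Let $Y^*$ solve the planar equation $\dive(\rho^{-1}\nabla Y^*)=0$, with values $0$ and $1$ on the two components of $\partial M$. By Hopf's lemma, $\nabla Y^*$ is nonzero and normal on $\partial M$. Interior critical points are isolated and have negative index (Hartman and Wintner~\cite{hawi}), and their indices add up to the Euler characteristic of $M$, which is zero. So there are none. The field $\rho^{-1}\nabla Y^*$, rotated by a right angle, is irrotational, tangent to $\partial M$ and has nonzero circulation, and its product with $\rho$ has zero planar divergence. We take as $\nabla Y$ the multiple of it with circulation $2\pi$. The last assertion holds because $Y^*$ is even in $x_3$.
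\end{proof}
The positive solutions of Pinney's equation $q''+q/4=q^{-3}$ are given by
\[
q(\xi)^2=a+\sqrt{a^2-4}\,\cos(\xi-\xi_0)\,,\qquad a=q^2/2+2q'^2+2q^{-2}\ge2\,,
\]
so all of them are $2\pi$-periodic. Put $\xi_c=\arccos(-7/9)$, and let $q_{s,\theta}$ be the solution with $q(\xi_c)=s>0$ and $q'(\xi_c)=\theta$. From now on $\xi=NY$, for an integer $N$ to be fixed in a moment. The functions $\Phi_{s,\theta}=q_{s,\theta}\circ\xi$ are equilibria of~\eqref{eq} for the nonlinearity
\[
f_0(x,u)=|\nabla\xi(x)|^2\,(u/4-u^{-3})\,.
\]
The potentials of the linearized problems are
\[
h_{s,\theta}=|\nabla\xi|^2\,(1/4+3\,\Phi_{s,\theta}^{-4})\,.
\]
They are analytic in $(s,\theta)$ and in $x'\in M$. We fix $x_0\in M$ with $\xi(x_0)=\xi_c$, so that $\Phi_{s,\theta}(x_0)=s$. The mean of $q^{-4}$ over a period is $a/8$, and the flux of $\nabla\xi$ through its level sets is constant. By the coarea formula,
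\begin{equation}\label{mean}
\int_Mh_{s,\theta}\to\infty\quad\text{as }|\theta|\to\infty\,.
\end{equation}
\par
The two solutions $q^2=\frac{17}4+\frac{15}4\cos\xi$ and $q^2=\frac52+\frac32\cos\xi$ take the same value $s_*=2/\sqrt3$ at $\xi_c$. They thus correspond to parameters $(s_*,\theta_0)$ and $(s_*,\theta_1)$, with $\theta_0<\theta_1$. We write $h_i=h_{s_*,\theta_i}$ and $D=h_1-h_0$.
\begin{prop}\label{prop-D}
If $N$ is large, there are $c,C>0$ such that
\[
c\,(1-\rho)\le D-D(x_*)\le C\,(1-\rho)\quad\text{near $x_*$ in $\bar M$}.
\]
\end{prop}
\begin{proof}
We have $D=N^2|\nabla Y|^2G(NY)$, where
\[
G(\xi)=3\big(\tfrac52+\tfrac32\cos\xi\big)^{-2}-3\big(\tfrac{17}4+\tfrac{15}4\cos\xi\big)^{-2}
\]
is even, $G(0)>0$ and $G''(0)>0$. Put $d=1-r$ and $\gamma=Y_\vartheta(x_*)\ne0$. Since $Y$ is odd in $\vartheta$ and $Y_r=0$ on $r=1$, we get $|\nabla Y|^2=\gamma^2(1+2d)+O(d^2+\vartheta^2)$. Hence
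\[
\frac{D-D(x_*)}{N^2}=2\gamma^2G(0)\,d+\tfrac12N^2\gamma^4G''(0)\,\vartheta^2+O(d^2+\vartheta^2)+O_N\big(\vartheta^2(d+\vartheta^2)\big),
\]
where the first remainder does not depend on $N$. For large $N$ this is comparable near $x_*$ with $d+\vartheta^2$, and so with $1-\rho$.
\end{proof}
We fix such an $N$ for the rest of the paper.

\section{The linearized problems. Closing of the spectral gaps}\label{sec-linear}\noindent
Let $H\subset L^2(U)$ be the space of functions which are odd under $\varphi\mapsto\beta-\varphi$. It is spanned by the functions $e(x')\cos k\varphi$ with {\em frequency\/} $k\in\K=\{\alpha,3\alpha,5\alpha,\dots\}$. If $h$ is a function on $M$, then $-\Delta-h$ acts on $H$ as the direct sum of the Neumann operators
\[
A_k(h)=-\Delta_M+k^2\rho^{-2}-h\quad\text{on }L^2(M)\,.
\]
We denote their eigenvalues by $\lambda_{k,1}(h)\le\lambda_{k,2}(h)\le\cdots$. The first result locates the eigenfunctions with a large frequency.
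\begin{prop}\label{prop-local}
Consider a sequence of normalized eigenfunctions $e$ of operators $A_k(h)$, with $h$ bounded in $C^1(\bar M)$, eigenvalues $E\to\infty$, and $k/\sqrt E\to b\in(0,1)$. Then:
\begin{itemize}
\item[(i)] $e\to0$ in $H^1(M\cap\{\rho<b'\})$ for every $b'<b$;
\item[(ii)] if $b$ is close to $1$, then $\liminf\int(1-\rho)\,e^2\ge c\,(1-b)$, with $c>0$ depending only on $M$.
\end{itemize}
\end{prop}
\begin{proof}
Put $W=k^2\rho^{-2}-h$. For a smooth function $g$,
\[
\int|\nabla(ge)|^2+(W-E)\,g^2e^2=\int|\nabla g|^2e^2.
\]
If $\supp g\subset\{\rho<b\}$, then $W-E\ge c_gE$ on this support. Using the identity with two nested cutoffs gives (i).
\par
For (ii), let $\mathcal V$ be the vector field $(r-1)\partial_r+\vartheta\,\partial_\vartheta$, cut off outside a neighbourhood of $x_*$. It is tangent to $\partial M$, its derivative at $x_*$ is the identity, and $|\mathcal V\cdot\nabla\rho^{-2}|\le C(1-\rho)$. Multiplying the equation by $\mathcal V\cdot\nabla e$ and integrating by parts,
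\[
2\int D\mathcal V(\nabla e,\nabla e)=\int(\mathcal V\cdot\nabla W)\,e^2+\int g\,\big(|\nabla e|^2+(W-E)\,e^2\big),
\]
where $g=\rho^{-1}\dive(\rho\mathcal V)$. The last integral equals $-\int e\,\nabla g\cdot\nabla e=O(\sqrt E)$. If $b$ is close to $1$, then $D\mathcal V\ge1/2$ on $\{\rho\ge2b-1\}$, so (i) yields $\int|\nabla e|^2\le CE\int(1-\rho)e^2+O(\sqrt E)$. Since
\[
E-k^2=\int|\nabla e|^2+k^2\int(\rho^{-2}-1)\,e^2+O(1)\,,
\]
we obtain $1-b^2\le C\int(1-\rho)e^2+o(1)$.
\end{proof}
As a consequence, the displacement of an eigenvalue between $h_0$ and $h_1$ depends on the ratio $k/\sqrt E$.
\begin{prop}\label{prop-shift}
There are $c_0,C_0>0$ with the following property. If $\delta>0$ is small, $E=\lambda_{k,j}(h_0)$ is large enough depending on $\delta$, and $|k/\sqrt E-(1-\delta)|\le\delta/2$, then
\[
c_0\,\delta\le\lambda_{k,j}(h_0)-\lambda_{k,j}(h_1)-D(x_*)\le C_0\,\delta\,.
\]
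\end{prop}
\begin{proof}
The function $t\mapsto\lambda_{k,j}(h_0+tD)$ is Lipschitz on $[0,1]$ and stays within $\|D\|_\infty$ of $E$. Its derivative is almost everywhere $-\int De^2$ for a corresponding normalized eigenfunction $e$. By Propositions~\ref{prop-D} and~\ref{prop-local}, $\int De^2-D(x_*)$ lies between two fixed positive multiples of $\delta$ when $E$ is large.
\end{proof}
The next result is the one which uses the irrational opening of $U$.
\begin{prop}\label{prop-dense}
There is $C_1>0$ with the following property. If $\delta>0$ is small and $E$ is large enough depending on $\delta$, then there are $k\in\K$ and $j\ge1$ with
\[
|k/\sqrt E-(1-\delta)|\le\delta/4\quad\text{and}\quad|\lambda_{k,j}(h_0)-E|\le C_1\delta^2.
\]
\end{prop}
\begin{proof}
Choose $a_0,a_1$ so that $V(r)=a_0+a_1r^{-2}$ agrees with $h_0|_{\vartheta=0}$ to first order at $r=1$. Then $|h_0-V|\le C\big((1-r)^2+|\vartheta|\big)$ on $M$. For a large $k\in\K$, an integer $l\ge0$ and $\tau>0$, put $\mu=k+l+\frac12$ and $\nu=(\mu^2-a_1)^{1/2}$. In terms of Bessel functions and Gegenbauer polynomials, the function
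\begin{equation}\label{sep}
e=r^{-1/2}J_\nu(\tau r)\,\cos^k\!\vartheta\;C_l^{k+1/2}(\sin\vartheta)
\end{equation}
solves $(-\Delta_M+k^2\rho^{-2}-V)\,e=(\tau^2-a_0)\,e$ on the half-disc $\{r<1,\ \rho>0\}$. It satisfies the Neumann condition on $r=1$ if $2\tau J_\nu'(\tau)-J_\nu(\tau)=0$. By two terms of Debye's expansions~\cite[\S10.19(ii)]{nist}, which are uniform for $\mu/\tau$ in compact subsets of $(0,1)$, the left-hand side is a nonvanishing multiple of $\sin\Theta(\mu,\tau)+O(\tau^{-2})$, where
\[
\Theta(\mu,\tau)=\tau S(\mu/\tau)-\frac\pi4+\frac{S_1(\mu/\tau)}\tau\,,\qquad S(b)=\sqrt{1-b^2}-b\arccos b\,,
\]
and $S_1$ is smooth on $(0,1)$.
\par
Put $b=1-\delta$ and $T=\sqrt{E+a_0}$, and let $\eps>0$ be small compared with $\delta$. For integers $n$ define $\mu_n$ by
\[
T\,S(\mu_n/T)=\pi n+\pi/4-S_1(b)/T\,.
\]
The inverse of $S$ is analytic and is not a polynomial. Hence there is a closed subinterval of $[b,b+\eps]$ on whose image under $S$ the third derivative of $S^{-1}$ does not vanish. Let $\mathcal N$ be the set of $n$ with $\mu_n/T$ in this subinterval. It consists of consecutive integers, and its cardinality is comparable with $T$.
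\par\smallskip
{\it Statement\/}: for large $T$ there are $n\in\mathcal N$, $k\in\K$ and $l\in\Z$ with
\[
b-2\eps<k/T<b-\eps\quad\text{and}\quad|k+l+\tfrac12-\mu_n|<\eps/T\,.
\]
\par
{\it Proof\/}. Take nonnegative, nonzero functions $\psi_1\in C_c^\infty(b-2\eps,b-\eps)$ and $\psi_2\in C_c^\infty(-\eps,\eps)$, and put
\[
\Sigma=\frac1{\#\mathcal N}\sum_{n\in\mathcal N}\sum_{k\in\K}\sum_{l\in\Z}\psi_1(k/T)\,\psi_2\big(T(\mu_n-\tfrac12-k-l)\big).
\]
Poisson summation in $l$, and then over the progression $\K$ of step $2\alpha$, gives
\[
\Sigma\ge c-C\sum_{j\neq0}\sum_{m\in\Z}\frac{|\sigma_j|}{(1+|j|/T)^{3}\,(1+T|2\alpha j-m|)^{3}}\,,\qquad\sigma_j=\frac1{\#\mathcal N}\sum_{n\in\mathcal N}e^{2\pi ij\mu_n},
\]
with $c,C>0$ independent of $T$. Since $2\alpha$ is a quadratic irrational, $|j|\,|2\alpha j-m|\ge c'>0$ for $j\ne0$. So the points $(j/T,\,T(2\alpha j-m))$ form a lattice which is separated uniformly in $T$, and the terms outside the square $[-R,R]^2$ contribute $O(1/R)$. Inside the square there are $O(R^2)$ terms, and they satisfy $c'/R\le|j|/T\le R$. For them the third derivative of $n\mapsto j\mu_n$ is comparable with $1/T$. Van der Corput's third derivative test~\cite[Ch.~2]{grko} bounds an exponential sum of length $L$, whose phase has third derivative of size $\Lambda$, by $O(L\Lambda^{1/6}+L^{1/2}\Lambda^{-1/6})$. Thus $\sigma_j=O_R(T^{-1/6})$. Choosing $R$ and then $T$ large, we get $\Sigma>0$, which proves the statement.
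\par\smallskip
For these values, $0<l<4\eps T$ and $|\Theta(\mu,T)-\pi n|\le C_\delta\,\eps/T$. Moreover, $\partial_\tau\Theta$ is close to $\sqrt{1-b^2}$. By the intermediate value theorem, the Neumann condition holds for some $\tau$ with $|\tau^2-T^2|\le C'_\delta\,\eps+o(1)$ as $T\to\infty$.
\par
Normalize~\eqref{sep} in $L^2$ of the half-disc. The proof of Proposition~\ref{prop-local}~(i) applies to it, because $k^2\rho^{-2}$ dominates $V$. So $e\to0$ in $H^1(\{\rho<b-3\eps\})$. The angular equation gives $\int e^2\tan^2\vartheta\le\mu^2/k^2-1\le C\eps$. Let $g$ be a cutoff supported in $\{\rho>3/4\}$, equal to $1$ on $\{\rho\ge9/10\}$ and with $g_r=0$ on $r=1$. Then $ge$ is in the domain of $A_k(h_0)$, $\|ge\|\to1$, and
\[
\|(A_k(h_0)-E)\,ge\|\le C(\delta+3\eps)^2+C\sqrt\eps+C'_\delta\,\eps+o(1)\,,
\]
with $C$ independent of $\delta$. It remains to take $\eps$ small and to apply the spectral theorem.
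\end{proof}
Fix $k_0$ such that $k_0^2>\sup h_{s,\theta}$ for $(s,\theta)$ in a neighbourhood of $\{s_*\}\times[\theta_0,\theta_1]$. Let $\Lambda_1(s,\theta)\le\Lambda_2(s,\theta)\le\cdots$ be the eigenvalues of all the operators $A_k(h_{s,\theta})$ with $k\in\K$ and $k\ge k_0$, taken together. None of their high gaps survives along the family.
\begin{teor}\label{teor-gaps}
There are an open interval $J\ni s_*$ and an integer $j_0$ such that, for any $s\in J$ and $j\ge j_0$, we have $\Lambda_j(s,\theta)=\Lambda_{j+1}(s,\theta)$ for some $\theta\in[\theta_0,\theta_1]$.
\end{teor}
\begin{proof}
Choose $\delta$, and then $\delta'$ and $\eta$, small enough that
\begin{equation}\label{choice}
c_0\delta>3C_1\delta^2+3C_1\delta'^2+C_0\delta'+4\eta\,.
\end{equation}
Choose $J$ so that $\|h_{s,\theta_i}-h_i\|_\infty\le\eta$ for $s\in J$ and $i=0,1$. Assume that $j$ is large and that $\Lambda_j<\Lambda_{j+1}$ on $\{s\}\times[\theta_0,\theta_1]$. Let $E(\theta)$ be the midpoint of this gap and $E_i=E(\theta_i)$. By continuity, each $\lambda_{k,m}(h_{s,\theta})$ with $k\ge k_0$ stays on one side of $E(\theta)$.
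\par
Proposition~\ref{prop-dense} with $\delta'$ gives an eigenvalue $\lambda_{k,m}(h_0)$ in the interval $[E_0-\eta-3C_1\delta'^2,\,E_0-\eta)$ to which Proposition~\ref{prop-shift} applies. Then $\lambda_{k,m}(h_{s,\theta_0})<E_0$, so $\lambda_{k,m}(h_{s,\theta_1})<E_1$, and
\[
E_1>E_0-D(x_*)-2\eta-3C_1\delta'^2-C_0\delta'.
\]
In the same way, using $\delta$ and an eigenvalue in $(E_0+\eta,\,E_0+\eta+3C_1\delta^2]$,
\[
E_1<E_0-D(x_*)+2\eta+3C_1\delta^2-c_0\delta\,.
\]
These two inequalities contradict~\eqref{choice}.
\end{proof}
We can now climb the spectrum along a curve on which the parameter $s$ increases.
\begin{teor}\label{teor-ladder}
There are an interval $I=(s_-,s_+)$ of length less than $1$, with $s_->0$, a bounded smooth function $\theta:I\to\R$, and smooth maps $\lambda:I\to\R$ and $e:I\to H\cap C^\infty(\bar U)$ such that:
\begin{itemize}
\item[(i)] $e(s)$ is a normalized Neumann eigenfunction of $-\Delta-h_{s,\theta(s)}$, with eigenvalue $\lambda(s)$;
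\item[(ii)] $\theta$ is constant near $s_-$, and $\lambda(s)\to\lambda_-<0$ as $s\to s_-$;
\item[(iii)] $\lambda(s)\to\infty$ as $s\to s_+$;
\item[(iv)] if $k$ is the largest frequency present in $e(s)$, then $A_k(h_{s,\theta(s)})>-1$.
\end{itemize}
\end{teor}
\begin{proof}
Locally in $(s,\theta)$, the part of $A_k(h_{s,\theta})$ in a bounded spectral window is represented by a real symmetric matrix which is analytic in $(s,\theta)$ (see Kato~\cite{kato}). By Kurdyka and Paunescu~\cite{kupa}, such a matrix becomes locally analytically diagonalizable after a locally finite sequence of blow-ups. In two variables the centres are points. Hence, off a countable set of points, all the eigenvalues and eigenfunctions are described by countably many analytic charts. In each chart, the set where two nonidentical analytic eigenvalues agree is a locally finite union of points and analytic arcs. Except for countably many values of $s$, this set is therefore the graph of an analytic function of $s$ near each of its points. We take $s_+\in J$ close to $s_*$, different from all these values and from the abscissas of the exceptional points.
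\par
By continuation along the segment $L=\{s_+\}\times[\theta_0,\theta_1]$ we obtain a sequence of {\em branches\/} $(\lambda_a,e_a)$. Each is a smooth eigenvalue and eigenfunction with a single frequency $k\ge k_0$, defined on a rectangular neighbourhood of $L$ which depends on $a$. The $e_a$ are orthonormal, and on $L$ the $\lambda_a$ list the $\Lambda_j$. The gradients of the $\lambda_a$ are uniformly bounded, so only finitely many of them meet a given bounded interval.
\par
Call two branches adjacent if their eigenvalues agree at some point of $L$. By the choice of $s_+$, they then agree along a smooth curve $\theta=\theta^*(s)$ through that point. This defines a locally finite graph. Since $L$ is connected, the branches which take the value $\Lambda_j$ somewhere on $L$ lie in one component of the graph. By Theorem~\ref{teor-gaps}, this component is the same for all $j\ge j_0$, and so it is infinite. It contains the simple branch $\lambda_{k_1,1}$ if $k_1\in\K$ is large. By K\"onig's lemma, there is a sequence $a_1,a_2,\dots$ of distinct branches starting with that one, in which $a_n$ and $a_{n+1}$ agree along a curve $\theta_n^*(s)$.
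\par
By~\eqref{mean}, $\lambda_{k_1,1}(h_{s_+,\theta})\to-\infty$ as $\theta\to-\infty$. Let $\theta_-$ be the largest $\theta<\theta_0$ at which this eigenvalue equals $-1/2$. Choose $s_-<s_1<s_1'<s_2<s_2'<\cdots$ converging to $s_+$, so fast that the objects used below are defined. On $(s_-,s_1]$ take the first eigenfunction of frequency $k_1$, while $\theta(s)$ goes from $\theta_-$ to the curve $\theta_1^*$. On $[s_n,s_n']$ take $\theta=\theta_n^*$ and
\[
e=e_{a_n}\cos\omega(s)+e_{a_{n+1}}\sin\omega(s)\,,
\]
where $\omega$ increases from $0$ to $\pi/2$ and is constant near the endpoints. On $[s_n',s_{n+1}]$ take $e=e_{a_{n+1}}$, and let $\theta$ pass smoothly from $\theta_n^*$ to $\theta_{n+1}^*$. Then (i) and (iii) hold. If $s_-$ is close to $s_+$, then (ii) holds, and so does (iv) on $(s_-,s_1]$. On the rest of $I$, (iv) follows from the choice of $k_0$.
\end{proof}
From now on we write $\Phi(s)=\Phi_{s,\theta(s)}$, $h(s)=h_{s,\theta(s)}$ and $\Psi=\partial_s\Phi$. Then $\Psi$ is a Neumann solution of $(\Delta+h)\Psi=0$, and $\Psi(x_0)=1$. It is the composition with $\xi$ of a nonzero solution of a second order linear ordinary differential equation. Hence $\nabla\Psi\ne0$ on the zero set of $\Psi$ in $\bar M$, and this set meets $\partial M$ transversally. The following property will allow us to control the tangent vector.
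\begin{prop}\label{prop-hautus}
Fix $s\in I$, and let $p\in H$ satisfy $(-\Delta-h)\,p=\lambda_p\,p$ with Neumann conditions and $\lambda_p\le\lambda$. If $\dive\big(p\,\Psi\,\nabla(e/\Psi)\big)=0$ on a nonempty open subset of $U$ where $\Psi>0$, then $p=0$.
\end{prop}
\begin{proof}
Put $\bar e=e/\Psi$ and $\bar p=p/\Psi$. For any function $m$,
\[
(-\Delta-h)(\Psi m)=-\Psi^{-1}\dive(\Psi^2\nabla m)\,.
\]
So the hypothesis reads $\nabla\bar p\cdot\nabla\bar e=\lambda\,\bar p\,\bar e$, and $\kappa=pe/\Psi$ satisfies
\[
(-\Delta-h)\,\kappa=(\lambda+\lambda_p)\,\kappa-2\Psi\,\nabla\bar p\cdot\nabla\bar e=(\lambda_p-\lambda)\,\kappa\,.
\]
By analyticity, this holds on all of $U\setminus\{\Psi=0\}$.
\par
Suppose that $p\ne0$. Both $e$ and $p$ have finitely many frequencies. Let $e_k\cos k\varphi$ and $p_l\cos l\varphi$ be their terms of largest frequency. The coefficient of $\cos(k+l)\varphi$ in $\kappa$ is $\kappa_*=e_kp_l/(2\Psi)$, which is nonzero by analyticity. It satisfies $A_{k+l}(h)\,\kappa_*=(\lambda_p-\lambda)\,\kappa_*$ where $\Psi\neq0$. Multiplying this equation by $\Psi^3$, we see that $e_kp_l\,|\nabla\Psi|^2=0$ on $\{\Psi=0\}$. Hence $\kappa_*$ is smooth on $\bar M$ and satisfies the Neumann condition. Thus $A_{k+l}(h)$ has the eigenvalue $\lambda_p-\lambda\le0$. But $\rho\le1$ and $k,l\ge\sqrt2$, so $A_{k+l}(h)\ge A_k(h)+6>0$ by Theorem~\ref{teor-ladder}~(iv). This is a contradiction.
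\end{proof}

\section{Slow solutions and localized feedback}\label{sec-slow}\noindent
The curve $\Phi(s)$ will be followed according to $ds/dt=v(s)$, for a very small smooth {\em speed\/} $v:I\to(0,\infty)$. Its derivatives are not uniformly bounded, so smallness has to be measured with weights. A {\em weight\/} is a positive continuous function on $I$. We say that a property holds {\em near the ends\/} if it holds outside some compact subset of $I$.
\par
A {\em smallness condition\/} on $v$ is a requirement $|v^{(i)}|\le\delta$ on $I$ for $0\le i\le n$, where $n$ and the weight $\delta$ are given. An {\em asymptotic condition\/} is the same requirement near the ends. Any finite set of smallness conditions and any countable set of asymptotic conditions can be met simultaneously. Indeed, it suffices to combine a locally finite partition of unity with small enough positive coefficients.
\begin{defi}
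Let $b\in C^\infty(I,Z)$, with $Z$ a Banach space, be given for each speed satisfying some smallness condition. We say that $b$ is {\em negligible\/} in $Z$ if, for every $j\ge0$ and every weight $\eps$:
\begin{itemize}
\item[(n1)] a further smallness condition on $v$ implies $\|b^{(j)}\|\le\eps$ on $I$;
\item[(n2)] some asymptotic condition on $v$ implies $\|b^{(j)}\|\le\eps$ near the ends.
\end{itemize}
\end{defi}
The speed $v$ itself is negligible. So are the derivatives of a negligible $b$, and $F(s,b(s))$ whenever $F$ is smooth near $I\times\{0\}$ with $F(s,0)=0$.
\par
We next fix the region where the controls act. Let $d(s)=\dist(s,\partial I)/4$. Since $\theta$ is bounded, the functions $\Phi(s)$ are uniformly Lipschitz in $x'$. Recall that $\Phi(s)(x_0)=s$ and $\Psi(s)(x_0)=1$. So there is a smooth weight $\ell\le d$ such that the disc $|x'-x_0|\le2\ell(s)$ lies in $M$, and on this disc
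\begin{equation}\label{ell}
\Psi(s')\ge1/2\ \text{ if }|s'-s|\le d(s)\,,\qquad|\Phi(s')-s'|\le d(s)/8\ \text{ for all }s'\in I.
\end{equation}
We put $\Omega=\{(s,x)\in I\times\bar U\mid|x'-x_0|<\ell(s)\}$, and we consider two settings.
\begin{itemize}
\item[(a)] $\HH=L^2(M)$. The controls at $s$ are the smooth functions on $M$ with compact support in $\{|x'-x_0|<\ell(s)\}$.
\item[(b)] $\HH=H$. The controls at $s$ are the smooth functions on $U$ with compact support in $\{|x'-x_0|<\ell(s),\ |\varphi-\beta/2|<\beta/4\}$ which are even under $\varphi\mapsto\beta-\varphi$.
\end{itemize}
In both, $\|\cdot\|$ is the norm of $\HH$, $\HH^1$ is the subspace of $H^1$ functions, with norm $\|\cdot\|_1$, and $\HH^2$ is the domain of the Neumann Laplacian. Let $A(s)=-\Delta+W(s)$, with $W$ smooth on $I\times\bar M$. Let $B(s)$ be a differential operator, with coefficients smooth on $\Omega$, which maps the controls at $s$ into $\HH$. We assume:
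\begin{itemize}
\item[(H)] for each $s\in I$, no eigenfunction of $A(s)$ in $\HH$ with eigenvalue $\le0$ is orthogonal to the range of $B(s)$.
\end{itemize}
A {\em feedback\/} is a sum $K(s)z=\sum_i\langle z,b_i(s)\rangle\chi_i$, locally finite in $s$, where $b_i\in C_c^\infty(I,\HH)$ and $\chi_i$ is a control at every $s\in\supp b_i$.
\begin{prop}\label{prop-feedback}
Under {\rm(H)}, there are a feedback $K$, a smooth family of quadratic forms $E_s$ equivalent to $\|\cdot\|_1^2$, and weights $c,C$ with the following property. For any speed $v$ and any $z\in C^1(I,\HH^2)$, if $vz'=-(A-BK)z+G$, then
\begin{equation}\label{lyap}
v\,\frac d{ds}E_s(z)\le-(c-Cv)\,E_s(z)+C\,\|G\|^2.
\end{equation}
\end{prop}
\begin{proof}
Fix $s_0\in I$. Split $\HH=\HH_-\oplus\HH_+$ according to the nonpositive and the positive eigenvalues of $A=A(s_0)$. By (H), there are finitely many controls $\chi_i$ at $s_0$ such that no eigenfunction in $\HH_-$ is orthogonal to all the $B\chi_i$. On $\HH_-$ define the symmetric operator $Q_-$ by
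\[
\langle Q_-\zeta,\zeta\rangle=2\int_0^\infty\sum_i\langle e^{t(A-1)}\zeta,B\chi_i\rangle^2\,dt\,.
\]
It is positive definite, and $\langle AQ_-\zeta,\zeta\rangle+\sum_i\langle\zeta,B\chi_i\rangle^2=\langle Q_-\zeta,\zeta\rangle$ on $\HH_-$. Extend it to $Q$ by a large multiple of the identity on $\HH_+$, so as to absorb the cross terms. Then, for some $c>0$,
\begin{equation}\label{lmi}
\langle A(s)Q\zeta,\zeta\rangle+\sum_i\langle\zeta,B(s)\chi_i\rangle^2\ge c\,\|\zeta\|^2,\qquad\zeta\in\HH^2,
\end{equation}
at $s=s_0$, and hence for $s$ near $s_0$.
\par
Take a locally finite partition of unity $\{\psi_a^2\}$, with $\psi_a\in C_c^\infty(I)$, subordinate to these neighbourhoods. Denote the corresponding data by $Q_a$ and $\chi_{a,i}$, and put
\[
Q(s)=\sum_a\psi_a^2\,Q_a\,,\qquad K(s)z=-\sum_{a,i}\psi_a^2\,\langle Q(s)^{-1}z,B(s)\chi_{a,i}\rangle\,\chi_{a,i}\,.
\]
The operator $Q(s)$ is positive definite, and is a multiple of the identity plus an operator of finite rank with range in $\HH^2$. Summing~\eqref{lmi} with $\zeta=Q(s)^{-1}z$ gives $\langle(A-BK)z,Q^{-1}z\rangle\ge c(s)\|z\|^2$. As $A-BK+\Delta$ is bounded on $\HH$, we also have
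\[
v\,\frac d{ds}\|\nabla z\|^2\le-\|\Delta z\|^2+C(s)\big(\|z\|^2+\|G\|^2\big).
\]
So~\eqref{lyap} holds for $E_s(z)=\langle Q(s)^{-1}z,z\rangle+\gamma(s)\|\nabla z\|^2$, with $\gamma$ a small enough smooth weight. The term $Cv$ accounts for the derivative of $E_s$ in $s$.
\end{proof}
\begin{prop}\label{prop-track}
Let $K$ be as above. Let $F:I\times\HH^1\times Z\to\HH$ be smooth, with all derivatives bounded on bounded sets, locally uniformly in $s$. Assume that $F(s,0,0)=0$ and $D_zF(s,0,0)=0$. If $\eta$ is negligible in $Z$, then
\begin{equation}\label{closed}
vz'=-(A-BK)\,z+F(s,z,\eta)
\end{equation}
has a solution $z\in C^\infty(I,\HH^2)$ which is negligible in $\HH^1$.
\end{prop}
\begin{proof}
In the time variable $t=\int ds/v$, equation~\eqref{closed} is semilinear parabolic. Its solutions are smooth in $s$ with values in $\HH^2$, and interior bounds for all their derivatives follow from a bound in $\HH^1$ (see Henry~\cite{henr}). The derivatives $z_j=z^{(j)}$ satisfy $vz_j'=-(A-BK)z_j+G_j$. Here $\|G_0\|\le o(1)\|z\|_1+C(s)\|\eta\|$ as $(z,\eta)\to0$. For $j\ge1$,
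\[
G_j=\big(D_zF(s,z,\eta)-jv'\big)\,z_j+R_j\,,
\]
where $R_j$ is a continuous function of $s$, of $z_0,\dots,z_{j-1}$, and of the derivatives of $\eta$ and $v$ up to order $j$. It vanishes when these $z_i$ and $\eta^{(i)}$ do.
\par
Thus~\eqref{lyap} gives a weight $\eps_*$ with the following property. For each $j$ and each smooth weight $\eps$ there is a weight $\wit\eps$ such that $y=E_s(z_j)/\eps$ satisfies
\begin{equation}\label{tube}
v\,y'\le\frac c2\,\Big(\frac12-y\Big)
\end{equation}
at every point where $\|z\|_1\le\eps_*$ and where $|v^{(i)}|$, $\|\eta^{(i)}\|$ $(i\le j)$ and $\|z_i\|_1$ $(i<j)$ are at most $\wit\eps$.
\par
Take smooth cutoffs $\psi_n$ which vanish near $s_-$ and equal $1$ on $[s_-+1/n,s_+)$. On a compact set only finitely many of them differ from $1$, so the functions $\psi_n\eta$ are negligible uniformly in $n$. Let $z^n$ be the solution of~\eqref{closed}, with $\psi_n\eta$ in place of $\eta$, which vanishes near $s_-$. Inequality~\eqref{tube} prevents $y$ from reaching $1$. The case $j=0$ shows that, under one smallness condition, $z^n$ exists on $I$ and $\|z^n\|_1\le\eps_*$. By the interior bounds, a subsequence converges with all its derivatives, locally uniformly in $\HH^1$, to a solution $z$ of~\eqref{closed}.
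\par
Induction on $j$ in~\eqref{tube} gives (n1) for the $z^n$, uniformly in $n$. In the same way it gives (n2) on a neighbourhood of $s_-$ which does not depend on $n$. Both bounds pass to $z$. Near $s_+$, we apply the induction to $z$ itself, adding the asymptotic condition $v\le c\,d$. Then $\int^{s_+}c/v\,ds=\infty$, so~\eqref{tube} gives $\limsup_{s\to s_+}y\le1/2$. This completes the proof of (n2).
\end{proof}

\section{An attractor with no finite-dimensional Lipschitz reduction}\label{sec-main}\noindent
We can now prove the main result of the paper.
\begin{teor}\label{teor-main}
Let $U\subset\R^3$ be the domain~\eqref{U}. There are a dissipative $f\in C^\infty(\bar U\times\R)$ and a family $u^\sigma$, $|\sigma|<\sigma_0$, of bounded entire solutions of~\eqref{eq} such that $w(t)=\partial_\sigma u^\sigma(t)|_{\sigma=0}$ exists in $C(\bar U)\cap H^1(U)$ and is nonzero for every $t$, and:
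\begin{itemize}
\item[(i)] $\lim_{t\to\infty}t^{-1}\ln\|w(t)\|_X=-\infty$ for $X=L^2(U)$, $H^1(U)$, $C(\bar U)$;
\item[(ii)] $w(t)/\|w(t)\|_X\to0$ weakly in $X$ as $t\to\infty$, for $X=L^2(U)$, $H^1(U)$.
\end{itemize}
Consequently, in $L^2(U)$ and in $H^1(U)$ the attractor $\A$ is not locally a finite-dimensional Lipschitz graph, and~\eqref{eq} has no inertial manifold. In none of the three spaces is there a Lipschitz inertial form.
\end{teor}
\begin{proof}
We shall impose finitely many smallness conditions and countably many asymptotic conditions on $v$, and then fix a speed which meets all of them. The first is $v\le d$. It makes the solution $s(t)$ of $ds/dt=v(s)$ an increasing diffeomorphism of $\R$ onto $I$, so functions of $s$ are also functions of $t$. We change $f_0$ for $u$ outside a compact subinterval of $(0,\infty)$, which contains the closure of the range of $\Phi$ in its interior, so that it is smooth and bounded with all its derivatives on $\bar M\times\R$.
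\par\smallskip
{\it Step 1: a controlled orbit\/}. In setting (a), take $A=-\Delta_M-h$ and let $B$ be the identity. Condition (H) holds because eigenfunctions are analytic in $M$. Take $\eta=v$ and
\[
F(s,z,\eta)=f_0(\cdot,\Phi+z)-f_0(\cdot,\Phi)-hz-\eta\,\Psi\,.
\]
This map is admissible in Proposition~\ref{prop-track}, since $H^1(M)\subset L^p(M)$ for all finite $p$. Let $z^0$ be the solution given by that proposition. Then $u_0=\Phi+z^0$ and $g=Kz^0$ satisfy the Neumann problem
\[
v\,\partial_su_0=\Delta u_0+f_0(x,u_0)+g\,.
\]
The function $g$ has its support in $\Omega$ and is negligible in every $C^i(\bar M)$. The equation expresses $\Delta_Mz^0$ in terms of $z^0$, $v\,\partial_sz^0$, $v$ and $g$. By elliptic regularity, $z^0$ is negligible in $H^2(M)$, then in $H^4(M)$, and so on. We impose $|z^0|\le d/8$ and $|\partial_sz^0|\le1/4$.
\par\smallskip
{\it Step 2: the values taken in the control region are never repeated\/}. Let $(s,x)\in\Omega$. If $|s'-s|\le d(s)$, then $\partial_su_0(s',x)\ge1/4$ by~\eqref{ell}. If $|s'-s|>d(s)$, then $d(s')\le2|s'-s|$, and~\eqref{ell} gives
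\[
|u_0(s',x)-u_0(s,x)-(s'-s)|\le\frac{d(s)}4+\frac{d(s)+d(s')}8<|s'-s|\,.
\]
Hence $u_0(s',x)\ne u_0(s,x)$ for all $s'\ne s$. It follows that $\Gamma(s,x)=(x,u_0(s,x))$ maps $\Omega$ diffeomorphically onto an open subset of $\bar U\times\R$, and that $\Gamma^{-1}(\Gamma(\Omega))=\Omega$.
\par
For a smooth function $b$ on $I\times\bar U$ with support in $\Omega$, define $\widehat b=b\circ\Gamma^{-1}$ on $\Gamma(\Omega)$ and $\widehat b=0$ elsewhere. Then $\widehat b\circ\Gamma=b$ on all of $I\times\bar U$. The function $\widehat b$ is smooth except possibly on
\[
\mathcal Z=\{(x,u)\mid x'=x_0,\ u=s_\pm\}\,,
\]
a set which does not meet the range of $\Gamma$. We require each derivative of $z^0$ to be bounded by $1$ near the ends. Then, near the ends, the derivatives of $\widehat b$ of order $j$ at $\Gamma(s,x)$ are bounded by those of $b$ up to order $j$, times a weight which does not depend on $v$. Suppose now that $b$ is negligible in every $C^i(\bar U)$. Countably many asymptotic conditions then make all the derivatives of $\widehat b$ tend to zero at $\mathcal Z$, so that
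\begin{equation}\label{hat}
\widehat b\in C_c^\infty(\bar U\times\R)\,.
\end{equation}
We shall use this for three functions $b$. The first one is $g$. It shows that $f_1=f_0+\widehat g$ is smooth, and $u_0$ solves the autonomous equation $u_t=\Delta u+f_1(x,u)$. The potential of the linearization along $u_0$ is
\[
h^0=\partial_uf_1(x,u_0)=\partial_uf_0(x,u_0)+\partial_sg/\partial_su_0\,,
\]
the last term being zero outside $\Omega$. Thus $h^0-h$ is negligible in $C(\bar M)$.
\par\smallskip
{\it Step 3: a controlled tangent vector\/}. In setting (b), take
\[
A=-\Delta-h-\lambda\,,\qquad B\chi=2\,\nabla\chi\cdot(\nabla e-e\,\nabla\ln\Psi)=2\,\Psi\,\nabla\chi\cdot\nabla(e/\Psi)\,.
\]
For $p\in H$ we have $\langle B\chi,p\rangle=-2\int\chi\,\dive\big(p\Psi\nabla(e/\Psi)\big)$, and this divergence is even under $\varphi\mapsto\beta-\varphi$. So (H) is Proposition~\ref{prop-hautus}. Let $K$ now denote the corresponding feedback. Take $\eta=(\eta_1,\eta_2,\eta_3)$ with $\eta_1=v$, $\eta_2=h^0-h$, and $\eta_3$ equal to $\nabla\ln(\partial_su_0/\Psi)$ times a cutoff which is $1$ on $\Omega$ and is supported in $|x'-x_0|<2\ell(s)$. This $\eta$ is negligible in the uniform norm. With $\chi=K(s)z$, put
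\[
F(s,z,\eta)=-\eta_1\,\partial_se+\eta_2\,(e+z)+2\,\nabla\chi\cdot(\nabla z-z\,\nabla\ln\Psi)-2\,(e+z)\,\nabla\chi\cdot\eta_3\,.
\]
This is a polynomial in $(z,\eta)$ with values in $H$, and Proposition~\ref{prop-track} applies. For the resulting $z$, the function
\[
\wit w(t)=\exp\Big(-\int_0^t\lambda(s(t'))\,dt'\Big)\,(e+z)
\]
satisfies the Neumann problem
\begin{equation}\label{wtilde}
\wit w_t=\Delta\wit w+h^0\,\wit w+2\,\nabla\chi\cdot\big(\nabla\wit w-\wit w\,\nabla\ln\partial_su_0\big)\,.
\end{equation}
The function $\chi=Kz$ has its support in $\Omega$ and is negligible in every $C^i(\bar U)$. We impose $\|z\|_1\le d$ and $|\chi|\le d$.
\par\smallskip
{\it Step 4: absorbing the second control in the nonlinearity\/}. By~\eqref{hat},
\[
\Xi(x,y)=y+\int_{-\infty}^y\big(e^{\widehat\chi(x,y')}-1\big)\,dy'
\]
is smooth on $\bar U\times\R$. For each $x$ it is an increasing diffeomorphism in $y$, and it is the identity when $x$ is near $\partial U$. Put $u=\Xi(x,u_0)$. Then $u$ is bounded, satisfies the Neumann condition, and $u_t=e^\chi\,\partial_tu_0$. By the chain rule,
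\[
u_t-\Delta u=e^\chi f_1(x,u_0)-(\Delta_x\Xi)(x,u_0)-b\,,\qquad b=e^\chi\Big(2\,\nabla\chi\cdot\nabla u_0-\frac{\partial_s\chi}{\partial_su_0}\,|\nabla u_0|^2\Big).
\]
This $b$ is supported in $\supp\chi$ and is negligible in every $C^i(\bar U)$, so~\eqref{hat} applies once more. Define $f\in C^\infty(\bar U\times\R)$ by
\[
f(x,\Xi(x,y))=e^{\widehat\chi(x,y)}f_1(x,y)-\Delta_x\Xi(x,y)-\widehat b(x,y)\,,
\]
and modify it for large $|u|$, away from the range of the solution, so that it becomes dissipative. Then $u$ is a bounded entire solution of~\eqref{eq}.
\par
We claim that $w=e^\chi\,\wit w$ solves the variational equation
\begin{equation}\label{var}
w_t=\Delta w+h^1w\,,\qquad h^1(t,x)=\partial_uf(x,u(t,x))\,.
\end{equation}
If $(s,x)\notin\supp\chi$, then $\widehat\chi$ and $\widehat b$ vanish near $\Gamma(s,x)$. There $\Xi-y$ does not depend on $y$, so $h^1=h^0$, and~\eqref{var} is~\eqref{wtilde}. On $\Omega$, the positive functions $\partial_tu_0$ and $u_t$ solve the linear equations with potentials $h^0$ and $h^1$, respectively. By~\eqref{wtilde}, the quotient $m=\wit w/\partial_tu_0=w/u_t$ satisfies
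\[
m_t=\Delta m+2\,\nabla(\ln\partial_tu_0+\chi)\cdot\nabla m=\Delta m+2\,\nabla\ln u_t\cdot\nabla m\,,
\]
which is equivalent to~\eqref{var}. The claim is proved.
\par
Since $\|e\|=1$, $\|z\|\le1/8$ and $|\chi|\le1/8$, the norm $\|w(t)\|_{L^2}$ is comparable with $\exp(-\int_0^t\lambda)$. As $\lambda\to\infty$, (i) holds in $L^2(U)$, and by parabolic smoothing in the other two spaces. For the same reason $e(s)\to0$ weakly in $L^2(U)$ as $s\to s_+$, while $z$ and $\chi$ tend to zero. This gives (ii) in $L^2(U)$. The compactness of $H^1(U)\subset L^2(U)$ then implies $\|w\|_{L^2}/\|w\|_{H^1}\to0$, which gives (ii) in $H^1(U)$.
\par\smallskip
{\it Step 5: $w$ is tangent to the attractor\/}. As $t\to-\infty$, $u(t)$ converges uniformly, by Theorem~\ref{teor-ladder}~(ii). So $h^1(t)$ converges uniformly to some $h_-$. Besides, $\|w(t)\|_\infty\le Ce^{\gamma t}$ for $t\le0$, with $\gamma=|\lambda_-|/2$. Choose $\gamma'\in(\gamma,2\gamma)$ outside the spectrum of $\Delta+h_-$. Consider the space of continuous maps $\zeta:(-\infty,-T]\to C(\bar U)$ with finite norm $\sup e^{-\gamma't}\|\zeta(t)\|_\infty$. By exponential dichotomy, the operator $\partial_t-\Delta-h_-$ has on it a bounded right inverse $\mathcal G$, with norm bounded independently of $T$. The function $u^\sigma=u+\sigma w+\zeta$ solves~\eqref{eq} for $t\le-T$ if
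\[
\zeta=\mathcal G\big[(h^1-h_-)\,\zeta+f(\cdot,u+\sigma w+\zeta)-f(\cdot,u)-h^1(\sigma w+\zeta)\big].
\]
The last three terms together are of quadratic order in $\sigma w+\zeta$, and $\gamma'<2\gamma$. For large $T$ and small $\sigma$, the contraction principle therefore gives a solution $\zeta=O(\sigma^2)$. Continued forwards, each $u^\sigma$ is a bounded entire solution, so it lies in $\A$. By the smooth dependence on initial data and parabolic smoothing, $\partial_\sigma u^\sigma(t)|_{\sigma=0}=w(t)$ in $C(\bar U)\cap H^1(U)$ for all $t$.
\par\smallskip
{\it Step 6: the consequences\/}. Let $X=L^2(U)$ or $H^1(U)$, and take $t_n\to\infty$ such that $u(t_n)$ converges to a point of $\A$. Suppose that $\|u_1-u_2\|_X\le|\Pi(u_1-u_2)|$ for $u_1,u_2\in\A$ near that point, with $\Pi$ of finite rank. Applying this to $u^\sigma(t_n)$ and $u(t_n)$, and letting $\sigma\to0$, we get $\|w(t_n)\|_X\le|\Pi w(t_n)|$ for large $n$. This contradicts (ii). So $\A$ is not locally a finite-dimensional Lipschitz graph, and there is no inertial manifold.
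\par
Finally, a Lipschitz inertial form would give constants $c,L>0$ with
\[
\|u^\sigma(t)-u(t)\|_X\ge c\,e^{-Lt}\,\|u^\sigma(0)-u(0)\|_X\,,\qquad t\ge0\,.
\]
Dividing by $|\sigma|$ and letting $\sigma\to0$ contradicts (i).
\end{proof}
The same $f$ gives an example on $U\times(0,1)^{m-3}\subset\R^m$ for every $m\ge3$, because the functions which do not depend on the additional variables form an invariant subspace.
\par
To finish, we return to the non-autonomous linear-dissipative equations considered in~\cite{clos}. Let $g$ be a smooth odd function which vanishes exactly on $[-1,1]$, with $y\,g(y)\le0$ and $g(y)/y\to-\infty$ as $|y|\to\infty$.
\begin{coro}
There are a continuous flow $(t,p)\mapsto p{\cdot}t$ on a compact metric space $P$ and a function $h\in C(P\times\bar U)$ such that the family of Neumann problems
\[
y_t=\Delta y+h(p{\cdot}t,x)\,y+g(y)\,,\qquad x\in U,\quad p\in P,
\]
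has the following properties:
\begin{itemize}
\item[(i)] the Sacker-Sell spectrum of its linear part contains $(-\infty,0]$;
\item[(ii)] for some $p\in P$, the cocycle attractor contains a nonzero solution $y(t)\in A(p{\cdot}t)$ which tends to zero faster than any exponential;
\item[(iii)] no bounded linear map $\Pi:L^2(U)\to\R^n$ satisfies $\|y_1-y_2\|_{L^2}\le|\Pi(y_1-y_2)|$ for all $y_1,y_2\in A(p)$ and all $p\in P$.
\end{itemize}
\end{coro}
\begin{proof}
The potential $h^1$ in~\eqref{var} is bounded and uniformly continuous. Let $P$ be its hull with the translation flow, and let $h(p,x)=p(0,x)$. For each $\gamma\le0$, the function $e^{-\gamma t}w(t)$ is bounded on $\R$. This excludes an exponential dichotomy at the rate $\gamma$, and proves (i). For small $\eps>0$ we have $|\eps w|\le1$, so $\eps w$ is a bounded entire solution of the nonlinear problem with $p=h^1$. As $0\in A(p)$ for every $p$, (ii) and (iii) follow from Theorem~\ref{teor-main}.
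\end{proof}
Here the upper Lyapunov exponent is positive, and the base flow is not minimal. The corollary shows that, over general compact bases, the reduction to the principal bundle obtained in~\cite{clos} at the null exponent has no counterpart of higher finite rank.

\end{document}
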